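\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\title{Restless parking on the integers:\\ critical exponents for activated random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
The critical behaviour of the parking process, in which cars perform random walks until they find a free space, is now well understood. If a parked car drives off again whenever another car arrives, we obtain activated random walk, a standard model of self-organised criticality whose critical density $\rho_c$ is not known explicitly. In this paper we determine critical exponents of symmetric activated random walk on $\bZ$, for every sleep rate, with Bernoulli or Poisson initial conditions. As the density $\rho$ increases to $\rho_c$, the expected number of visits to a site is $(\rho_c-\rho)^{-3+o(1)}$. At $\rho=\rho_c$, an interval of length $n$ loses $n^{1/2+o(1)}$ cars in expectation, and its sites are visited $n^{3/2+o(1)}$ times on average. The main step is a square-root concentration bound for the number of cars that an interval can hold. This bound also shows that the stationary driven system contains $\rho_c n+O(n^{1/2+\eps})$ cars, and it locates the transition from fast to slow stabilisation on the cycle to the same accuracy.
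\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $0<p<1$, and give each integer, independently, a car with probability $p$ and an empty parking space otherwise. Every car follows its own simple symmetric random walk until it meets a free space, where it stays for ever. This \emph{parking process} is due to Damron, Gravner, Junge, Lyu and Sivakoff \cite{DGJLS}, who found a phase transition at $p=1/2$ and asked for its critical exponents. Przykucki, Roberts and Scott \cite{PRS} showed that at $p=1/2$ the mean distance driven by time $t$ is $t^{3/4}$ up to a logarithmic factor, and that for $p<1/2$ the mean length of the whole journey is $O((1/2-p)^{-6})$. Johnson, Junge, Lyu and Sivakoff \cite{JJLS} proved that the correct exponent is $3$ rather than $6$. Bou-Rabee and Panagiotis \cite{BP} have recently found the orders of both quantities on $\bZ^d$ for every $d$. All of these arguments rely on knowing how many cars a region can hold, namely one for each space.

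We study a model in which this number is itself random. In \emph{activated random walk} (ARW) with sleep rate $\lambda\in(0,\infty)$, every site of $\bZ$ has a space, and every car is either \emph{active} or \emph{parked} (the usual word is \emph{sleeping}). Active cars perform independent simple symmetric random walks at rate $1$. An active car that is alone at its site parks at rate $\lambda$, and a parked car becomes active again when another car arrives. The parking process corresponds to $\lambda=\infty$, with either zero or two cars at each site initially. For finite $\lambda$, a single car can set off an avalanche, and ARW is one of the principal models of self-organised criticality; see the surveys \cite{DRS,Rolla,LS}.

Fix $\lambda\in(0,\infty)$. Unless we say otherwise, site $x$ starts with $\eta(x)$ active cars, where the $\eta(x)$ are independent with mean $\rho$, and are either all Bernoulli or all Poisson. The \emph{process on a finite interval} $I$ uses only the cars that start in $I$, and removes them when they leave $I$. Let $V_I(x)$ be the number of visits to $x$ in this process, counting the cars that start at $x$. In the usual coupling these numbers increase with $I$, and
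\[
 V=\lim_{n\to\infty}V_{[-n,n]}(0)
\]
is distributed as the total number of visits to the origin in the process on $\bZ$. By mass transport, it also measures the mean journey length of a car.

We also consider the process on $[n]=\{1,\dots,n\}$ started with one active car at every site. Let $\sigma_n$ be its final configuration and let $S_n$ be the number of cars in $\sigma_n$. Levine and Liang \cite{LL} showed that the law of $\sigma_n$ is stationary for the \emph{driven} chain, in which we add an active car at any chosen site and wait for all cars to park or leave. The following theorem collects the known facts that we use.

\begin{thm}\label{thm:known}
There is a number $\rho_c=\rho_c(\lambda)\in(0,1)$ with the following properties.
\begin{enumerate}
\item Almost surely, $V<\infty$ if $\rho<\rho_c$ and $V=\infty$ if $\rho>\rho_c$ {\rm\cite{RS,HRR,RSZ}}.
\item $\bE[S_n]/n\to\rho_c$ as $n\to\infty$ {\rm\cite{HJJ}}.
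\end{enumerate}
\end{thm}

The second statement is the one-dimensional \emph{density conjecture}, proved by Hoffman, Johnson and Junge (see \cite{Forien} for another proof). More recently, Johnson and Richey \cite{JR} showed that $\bE[V]<\infty$ below $\rho_c$, and Johnson, Junge and Meisel \cite{JJM} showed that $\sigma_n$ has density close to $\rho_c$ on subintervals down to length of order $\log n$. Finding critical exponents is a long-standing problem \cite{DRS,Rolla}. Besides the results for $\lambda=\infty$, there are results for totally asymmetric walks \cite{CRS}, but we know of no exact exponent in the literature for symmetric walks with finite $\lambda$.

Our first two theorems give such exponents. They are the counterparts for ARW of the two main theorems of \cite{PRS}, and the first describes the approach to criticality.

\begin{thm}\label{thm:sub}
For every $\lambda\in(0,\infty)$ and every fixed $k\ge1$, as $\rho\nearrow\rho_c$ we have
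\[
 \bE[V^k]=(\rho_c-\rho)^{-3k+o(1)}.
\]
\end{thm}

The second concerns the critical point itself.

\begin{thm}\label{thm:crit}
Let $\lambda\in(0,\infty)$ and $\rho=\rho_c$. In the process on $[n]$, the expected number of cars that leave the interval is $n^{1/2+o(1)}$, and
\[
 \frac1n\sum_{x\in[n]}\bE\big[V_{[n]}(x)\big]=n^{3/2+o(1)}.
\]
\end{thm}

\begin{rem}
Here is a heuristic for these exponents. Suppose that an interval of length $n$ could hold exactly $\rho_c n$ cars. At density $\rho_c-\delta$ it has room for $\delta n$ more on average, while the number of cars that start in it fluctuates by about $\sqrt n$. Surpluses therefore occur up to length $n\approx\delta^{-2}$. Clearing a surplus of $\sqrt n$ cars takes about $n^2$ steps per car, shared among $n$ sites, which gives $n^{3/2}\approx\delta^{-3}$ visits per site. The same count gives the exponent $3/4$ in \cite{PRS}, with $t=n^2$.

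The difficulty is that the number of cars held by an interval depends on the whole history of the traffic through it, and one extra car can change it drastically. Most of our work goes into showing that its fluctuations are, up to a factor $n^{o(1)}$, no larger than those of the initial configuration.
\end{rem}

The same estimate gives the density conjecture with a square-root error term, on all scales above a power of $\log n$. Write $\sigma_n(I)$ for the number of cars of $\sigma_n$ in $I$.

\begin{thm}\label{thm:stat}
For all $\lambda\in(0,\infty)$ and $\eps>0$ there are $C,c>0$ such that, for $1\le m\le n$,
\[
 \bP\Big[\,|\sigma_n(I)-\rho_c m|>m^{1/2+\eps}\text{ for some interval $I\subseteq[n]$ with $m$ sites}\Big]\le Cn^5\exp(-m^c).
\]
\end{thm}

It also bounds the width of the transition on the cycle, which was located to within $o(n)$ cars in \cite{HJJ}.

\begin{thm}\label{thm:cycle}
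For all $\lambda\in(0,\infty)$ and $\eps>0$ there are $C,c>0$ such that the following holds. Place $k$ active cars independently and uniformly on a cycle of length $n$. With probability at least $1-C\exp(-n^c)$, the total number of visits is at most $n^3$ if $k\le\rho_c n-n^{1/2+\eps}$, and is at least $\exp(n^c)$ if $k\ge\rho_c n+n^{1/2+\eps}$.
\end{thm}

We prove all four theorems by studying the \emph{capacity} of an interval, which is the largest number of cars that it can be made to hold when the traffic across its left edge is prescribed. This is a version of the highest row reached in the layer percolation of \cite{HJJ}, and its superadditivity and its invariance under shifts of the instructions come from that paper. Our contribution is to show that it is concentrated on the square-root scale. We reveal the interval from left to right, one block at a time, and show that resampling a block can be compensated by a shift of all the instructions not yet revealed. Thus a bound on the fluctuations of the blocks yields a bound, with a better exponent, for the whole interval. The use of a martingale follows Kesten's work on first-passage percolation \cite{Kesten}, and the passage from concentration to a bound on the mean is in the spirit of Alexander \cite{Alexander}.

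Section~\ref{sec:model} introduces flows and capacity, and Section~\ref{sec:prob} contains the probabilistic estimates that we need. The concentration of the capacity is proved in Section~\ref{sec:conc}. We deduce Theorems~\ref{thm:stat} and~\ref{thm:cycle} in Section~\ref{sec:stat}. The upper bounds in Theorems~\ref{thm:sub} and~\ref{thm:crit} are proved in Section~\ref{sec:upper} and the lower bounds in Section~\ref{sec:lower}. Section~\ref{sec:questions} lists some open problems.

Intervals are intervals of integers, $|I|$ is the number of sites in $I$, and $\eta(I)=\sum_{x\in I}\eta(x)$. We write $\|\cdot\|$ for the maximum norm on $\bZ^2$. Positive constants $C,c$ may change from line to line. They depend only on $\lambda$ and on the fixed exponents in the statement at hand. An event with a scale parameter $m$ holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $C\exp(-m^c)$. When proving such a statement we may assume that $m$ is large, take union bounds over polynomially many events, and replace $m$ by a fixed positive power of $m$.

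\section{Model specifics, flows, and capacity}
\label{sec:model}

In this section and the next two, $\eta$ is a deterministic configuration of active cars.

\subsection{The space-based model}

We use the site-wise construction of ARW (see \cite{RS} and \cite[Section 2]{Rolla}), which is the analogue of the space-based model of \cite{PRS}. Every site holds a stack of independent instructions. An instruction says ``park'' with probability $\lambda/(1+\lambda)$, and otherwise says ``left'' or ``right'' with equal probabilities. An instruction to park has no effect unless the car is alone. The \emph{abelian property} states that, on a finite interval or a cycle, the final configuration and the number of instructions used at each site do not depend on the order in which the cars are moved. They have the same law as in the continuous-time process.

For $j\ge1$, let $e^x_j\in\{\text{left},\text{right}\}$ be the $j$th jump instruction at $x$. Let $s^x_j=1$ if there is an instruction to park between the $(j-1)$th and $j$th jump instructions, and let $s^x_j=0$ otherwise. All these variables are independent. A site $x$ that has received $k\ge1$ cars, including its initial cars, comes to rest exactly when it has sent away $k-s^x_k$ of them. Note that $k-s^x_k$ is nondecreasing in $k$.

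For integers $a,b\ge0$, the \emph{process on $I$ with inputs $(a,b)$} has $a$ additional cars entering $I$ from the left and $b$ entering from the right. Let $L_I(a,b)$ and $R_I(a,b)$ be the numbers of cars that leave through the left and right ends. By the abelian property, if the process on a larger interval sends exactly $a$ and $b$ cars into $I$, then inside $I$ it agrees with the process on $I$ with inputs $(a,b)$.

To obtain an exact symmetry, we extend the stacks to all indices $j\in\bZ$. We set $e^x_0=\text{left}$, and take the other new variables to be independent, with the same laws as before. Let
\[
 \dots<\kappa_x(-1)<\kappa_x(0)=0<\kappa_x(1)<\dots
\]
be the indices $j$ with $e^x_j=\text{left}$, and put $T_x(i)=\kappa_x(i)-i$. Then $T_x(0)=0$, and the increments of $T_x$ are independent geometric variables on $\{0,1,\dots\}$ with mean $1$. In particular, for each fixed $i$, shifting the indices of the stack at $x$ by $\kappa_x(i)$ preserves its law.

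For $k\in\bZ$, let $A_x(k)$ be the integer $i$ with $\kappa_x(i)\le k-s^x_k<\kappa_x(i+1)$, and let $B_x(k)=k-s^x_k-A_x(k)$. Both functions are nondecreasing, and
\begin{equation}\label{eq:AB}
 T_x(A_x(k))\le B_x(k)\le T_x(A_x(k)+1).
\end{equation}
For $k\ge1$, a site that has received $k$ cars sends $A_x(k)$ of them to the left and $B_x(k)$ to the right. For $k=0$ we have $A_x(0),B_x(0)\le0$.

\subsection{Flows}

In the following definition, $\ell_x$ and $r_x$ should be read as allowances for the numbers of cars that $x$ sends to the left and to the right.

\begin{defn}
A \emph{flow} on $I=\{y+1,\dots,z\}$ is a sequence of \emph{states} $(r_x,\ell_{x+1})\in\bZ^2$, for $y\le x\le z$, such that for every $x\in I$,
\[
 \ell_x\ge A_x(k_x)\quad\text{and}\quad r_x\ge B_x(k_x),\qquad\text{where }k_x=\eta(x)+r_{x-1}+\ell_{x+1}.
\]
The flow \emph{starts} at $(r_y,\ell_{y+1})$ and \emph{ends} at $(r_z,\ell_{z+1})$. Its \emph{inputs} are $r_y$ and $\ell_{z+1}$, and its \emph{outputs} are $\ell_{y+1}$ and $r_z$. The \emph{current} of a state $p=(r,\ell)$ is $v(p)=\ell-r$, and we write $v_x=\ell_{x+1}-r_x$. The \emph{gain} of the flow at $x\in I$ is
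\begin{equation}\label{eq:gain}
 g_x=k_x-\ell_x-r_x=\eta(x)+v_x-v_{x-1},
\end{equation}
and its gain on a subinterval is the sum of its gains at the sites of that subinterval.
\end{defn}

We always have $g_x\le s^x_{k_x}\le1$. Flows can be restricted to subintervals, and can be concatenated at a common state. Increasing an output of a flow gives another flow, since the outputs do not appear in any $k_x$ with $x\in I$.

The numbers of cars that cross each edge in the process on $I$ with inputs $(a,b)$ form a nonnegative flow, which we call the \emph{traffic} of the process. Its gain is the number of cars that end up parked. The next lemma is the standard least action principle.

\begin{lem}\label{lem:least}
Take a nonnegative flow on $I$, and a process with the same stacks and the same initial configuration. Suppose that the numbers of cars entering $I$ from the left and right are at most the corresponding inputs of the flow. Then each $x\in I$ receives at most $k_x$ cars, sends at most $\ell_x$ to the left, and sends at most $r_x$ to the right. The same conclusion holds for a nonnegative flow around a cycle and the process on that cycle.
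\end{lem}

\begin{proof}
Move the cars one at a time. While no allowance has been exceeded, each site $x$ has received some number $k\le k_x$ of cars. If it now makes a jump, then $k\ge1$ and it has made at most $k-s^x_k\le k_x-s^x_{k_x}$ jumps in all. Of these, at most $A_x(k_x)\le\ell_x$ go left and at most $B_x(k_x)\le r_x$ go right. So no allowance is ever exceeded.
\end{proof}

\subsection{Capacity}

\begin{defn}
The \emph{capacity} $Z_I(p)$ is the largest gain of a flow on $I$ that starts at the state $p$. A flow achieving this gain is \emph{optimal}.
\end{defn}

Flows here are allowed to take negative values, and the right input is not prescribed. These two freedoms give us the following symmetry (compare the shifts of layer percolation in \cite{HJJ}).

\begin{lem}\label{lem:shift}
We have $0\le Z_I(p)\le|I|$. Moreover, for $d\in\bZ^2$, the joint law of $(Z_I(p+d))_{p\in\bZ^2}$ depends only on $|I|$, and not on $d$ or $\eta$.
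\end{lem}

\begin{proof}
Let $I=\{y+1,\dots,z\}$. Put $(\hat r_y,\hat\ell_{y+1})=d$, and for $x\in I$ define
\[
 \hat r_x=T_x(\hat\ell_x),\qquad \hat\ell_{x+1}=\hat\ell_x+\hat r_x-\hat r_{x-1}-\eta(x).
\]
Then $\hat k_x=\hat\ell_x+\hat r_x=\kappa_x(\hat\ell_x)$, so $A_x(\hat k_x)\le\hat\ell_x$ and $B_x(\hat k_x)\le\hat r_x$. Hence this is a flow with zero gain at every site. As $d$ is arbitrary and gains are at most $1$ per site, the first claim follows.

Now shift the indices of the stack at each $x\in I$ by $\hat k_x$. The number $\hat\ell_x$ depends only on the stacks to the left of $x$, so the shifted stacks have the same joint law as the original ones. The functions that they define are
\[
 A'_x(k)=A_x(k+\hat k_x)-\hat\ell_x,\qquad B'_x(k)=B_x(k+\hat k_x)-\hat r_x.
\]
Subtracting the flow $(\hat r,\hat\ell)$ is therefore a gain-preserving bijection from the flows for $\eta$ that start at $p+d$ to the flows for the empty configuration and the shifted stacks that start at $p$. This holds for all $p$ at once, which proves the second claim.
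\end{proof}

Let $Z_n$ denote a random variable with the law of $Z_{[n]}(p)$. By following an optimal flow on $[n]$ with an optimal flow on the next $m$ sites, we see that $\bE[Z_{n+m}]\ge\bE[Z_n]+\bE[Z_m]$. Fekete's lemma gives
\begin{equation}\label{eq:fekete}
 \rho_*:=\lim_{n\to\infty}\frac{\bE[Z_n]}{n}=\sup_{n\ge1}\frac{\bE[Z_n]}{n}\in[0,1].
\end{equation}
We shall see in Section~\ref{sec:stat} that $\rho_*=\rho_c$. Our main technical result is the following.

\begin{thm}\label{thm:capacity}
For every $\eps>0$, we have $|Z_n-\rho_*n|\le n^{1/2+\eps}$ w.o.p.
\end{thm}

\section{Probabilistic bounds}
\label{sec:prob}

If an event $\cG$ holds w.o.p.\ at scale $n$, then Markov's inequality shows that, for any $\sigma$-algebra $\cF$,
\begin{equation}\label{eq:markov}
 \bP[\cG^c\mid\cF]\le n^{-2}\quad\text{w.o.p.}
\end{equation}
This gives a standard variant of Azuma's inequality.

\begin{lem}\label{lem:azuma}
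Let $N\le n$ and $K\ge1$, and let $(M_i)_{i=0}^N$ be a martingale with values in $[0,n]$. Suppose that $|M_i-M_{i-1}|\le K$ w.o.p.\ at scale $n$, uniformly in $i$. Then for every $\eps>0$ we have $|M_N-M_0|\le n^\eps K\sqrt N$ w.o.p.
\end{lem}

\begin{proof}
Let $D_i=M_i-M_{i-1}$ if $|M_i-M_{i-1}|\le K$, and let $D_i=0$ otherwise. Then w.o.p.\ $M_N-M_0=\sum_iD_i$. By \eqref{eq:markov}, w.o.p.\ the conditional mean of each $D_i$ given the past is at most $1/n$ in absolute value. Subtracting these means leaves martingale differences bounded by $2K$, to which we apply Azuma's inequality.
\end{proof}

The next lemma says that the currents of a flow approximately determine its values. It holds for all flows simultaneously, which matters because optimal flows are not adapted to the stacks from left to right.

\begin{lem}\label{lem:track}
Let $0<\eps\le1/4$ and $W\ge2\sqrt m$. Let $f:\{0,\dots,m+1\}\to\bR$ have $f(0)\in\bZ$ and second differences at most $1$ in absolute value. Put $F_x=xW+\max_{y\le x}|f(y)|$. Then w.o.p.\ every flow on $[m]$ with
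\[
 r_0=f(0)\qquad\text{and}\qquad |v_x-(f(x+1)-f(x))|\le W\quad(0\le x\le m)
\]
satisfies
\[
 |\ell_x-f(x)|,\ |r_x-f(x)|\le20xW+m^\eps\sqrt{xF_x}
\]
for all $x\ge1$ for which the left-hand side is defined.
\end{lem}

We prove this by trapping every such flow between two sequences that are adapted.

\begin{proof}
Let $w_x=\lfloor f(x+1)-f(x)\rfloor$ and $K=\lceil2W+2\rceil\le4W$. For a flow as in the statement we have $|v_x-w_x|\le K$. Also, by \eqref{eq:gain} and since $\eta\ge0$,
\[
 (\ell_x-A_x(k_x))+(r_x-B_x(k_x))=s^x_{k_x}-g_x\le1+v_{x-1}-v_x\le K.
\]
Both terms on the left are nonnegative, so \eqref{eq:AB} gives
\[
 T_x(\ell_x-K)\le r_x\le T_x(\ell_x+K)+K.
\]
Define $u_1^\pm=f(0)+w_0\pm3K$ and $u^\pm_{x+1}=T_x(u^\pm_x)+w_x\pm3K$. Since $\ell_{x+1}=r_x+v_x$ and $T_x$ is nondecreasing, induction on $x$ shows that
\begin{equation}\label{eq:trap}
 u_x^-+K\le\ell_x\le u^+_x-K\qquad\text{and}\qquad T_x(u^-_x)\le r_x\le T_x(u^+_x)+K.
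\end{equation}
The value $u_y^\pm$ depends only on the stacks to the left of $y$. Hence $M^\pm_x=\sum_{y\le x}(T_y(u_y^\pm)-u_y^\pm)$ is a martingale, and
\begin{equation}\label{eq:drift}
 |u_x^\pm-f(x)-M^\pm_{x-1}|=|T_x(u^\pm_x)-f(x)-M^\pm_x|\le x+3Kx.
\end{equation}

Fix $x$ and a sign, and stop the martingale when its absolute value first exceeds $m^\eps\sqrt{xF_x}$. This threshold is at most $F_x$, because $F_x\ge xm^{2\eps}$. By \eqref{eq:drift}, each of the first $x$ increments of the stopped martingale is, conditionally on the past and up to sign, a sum of at most $CF_x$ independent centred geometric variables. Its conditional moment generating function is therefore at most $\exp(C\theta^2F_x)$ for $|\theta|\le c$. Taking $\theta=\pm c/\sqrt{xF_x}$, we find that the martingale is stopped by time $x\wedge m$ with probability at most $C\exp(-cm^\eps)$. A union bound over $x$, together with \eqref{eq:trap} and \eqref{eq:drift}, completes the proof.
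\end{proof}

A first consequence is a crude bound that will allow us to take union bounds over states.

\begin{cor}\label{cor:crude}
Suppose that $\eta([m])\le2m$ and $\|p\|\le m^4$. Then w.o.p.\ every state of every optimal flow on $[m]$ starting at $p$ has norm at most $m^6$.
\end{cor}

\begin{proof}
An optimal flow has nonnegative total gain, and gains at most $1$ at each site. So its gain on $[x]$ lies between $-m$ and $m$, and \eqref{eq:gain} gives $|v_x-v_0|\le3m$. Apply Lemma~\ref{lem:track} with $f(x)=r_0+xv_0$ and $W=3m$.
\end{proof}

\section{Concentration of the capacity}
\label{sec:conc}

\subsection{Outline of proof}

Say that $\alpha\in(1/2,1]$ is \emph{admissible} if $|Z_n-\rho_*n|\le n^\alpha$ w.o.p. The exponent $1$ is trivially admissible. Theorem~\ref{thm:capacity} therefore follows by iterating the next proposition, since the iterates of $\alpha\mapsto\frac34\alpha+\frac18$ decrease to $1/2$.

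\begin{prop}\label{prop:improve}
If $\alpha$ is admissible, then so is every $\alpha'\in(\frac34\alpha+\frac18,1]$.
\end{prop}

We first show that, if $\alpha$ is admissible, then the outputs of a block of length $m$ are within about $m^\alpha$ of fixed linear functions of its inputs. This holds for all inputs up to $m^{1+2\alpha}$. An optimal flow on $[n]$ varies by only about $n^{1+\alpha}$, so it fits into this range when $m=n^{3/4}$.

Now suppose that we resample one block. By lowering the right input of that block by about $m^{1+\alpha}$, we can ensure that it sends no more cars to the left than before. Nothing to the left of the block then needs to change. To the right of the block, all the relevant states are translated by one common vector, and by Lemma~\ref{lem:shift} this costs only about $m^\alpha$ in expectation. We obtain a martingale with $n/m$ increments of size about $m^\alpha$, and hence fluctuations of size about $n^{1/8}m^\alpha=n^{1/8+3\alpha/4}$.

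\subsection{The response of a block}

In this subsection we assume that $\alpha$ is admissible. For $\rho\in[0,1]$, call $\eta$ \emph{$(\rho,\alpha)$-even} on an interval $I$ if
\[
 \big|\eta(J)-\rho|J|\big|\le|I|^\alpha\qquad\text{for every subinterval }J\subseteq I.
\]
For any $\eta$, Lemma~\ref{lem:shift} and a union bound show that w.o.p.
\begin{equation}\label{eq:uniform}
 Z_J(p)\le\rho_*|J|+m^\alpha\qquad\text{for all intervals $J\subseteq[m]$ and all $p$ with $\|p\|\le m^6$.}
\end{equation}
Indeed, the inequality is trivial when $|J|\le\sqrt m$, and otherwise we can use admissibility at scale $|J|$. It follows that an optimal flow must collect its gain at a steady rate.

\begin{lem}\label{lem:steady}
Let $\eta$ be $(\rho,\alpha)$-even on $[m]$, and let $\|p\|\le m^4$. Then w.o.p.\ every optimal flow on $[m]$ starting at $p$ satisfies
\[
 |v_x-v_0-(\rho_*-\rho)x|\le3m^\alpha\qquad(0\le x\le m).
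\]
\end{lem}

\begin{proof}
By Corollary~\ref{cor:crude} and \eqref{eq:uniform}, w.o.p.\ every optimal flow gains at most $\rho_*x+m^\alpha$ on $[x]$, and at most $\rho_*(m-x)+m^\alpha$ on $[m]\setminus[x]$, for all $x$. By admissibility, w.o.p.\ its total gain is at least $\rho_*m-m^\alpha$. So its gain on $[x]$ is within $2m^\alpha$ of $\rho_*x$. By \eqref{eq:gain}, this gain equals $v_x-v_0+\eta([x])$.
\end{proof}

We now use optimal flows as barriers for the actual process.

\begin{lem}\label{lem:barrier}
Let $0<\eps\le1/4$, and let $\eta$ be $(\rho,\alpha)$-even on $[m]$. Let $f$ be a polynomial with $f''\equiv\rho_*-\rho$ such that $0\le f\le m^{1+2\alpha}$ on the real interval $[0,m+1]$. Put $a=\lfloor f(0)\rfloor$ and $b=\lfloor f(m+1)\rfloor$. Then w.o.p.
\[
 L_{[m]}(a,b)\le f(1)+m^{\alpha+\eps},\qquad R_{[m]}(a,b)\le f(m)+m^{\alpha+\eps},
\]
and in the process on $[m]$ with inputs $(a,b)$, every site $x$ receives at most $2f(x)+m^{1+\alpha+\eps}$ cars.
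\end{lem}

\begin{proof}
Let $\tilde f(x)=f(x)+\theta+xm^{\alpha+\eps/2}$, where $\theta\in[0,1)$ is chosen so that $\tilde f(0)$ is an integer. Take an optimal flow on $[m]$ starting at $(r_0,\ell_1)=(\tilde f(0),\lceil\tilde f(1)\rceil)$. By Lemma~\ref{lem:steady}, w.o.p.\ its currents satisfy $|v_x-(\tilde f(x+1)-\tilde f(x))|\le4m^\alpha$.

We apply Lemma~\ref{lem:track} to $\tilde f$, with $W=4m^\alpha$ and with $\eps/4$ in place of $\eps$. Our assumptions on $f$ imply that $|f'|\le3m^{2\alpha}$ on $[0,m+1]$, and so $F_x\le f(x)+Cxm^{2\alpha}$. Hence w.o.p., for all $x\ge1$,
\begin{equation}\label{eq:err}
 |\ell_x-\tilde f(x)|,\ |r_x-\tilde f(x)|\le m^{\eps/4}\sqrt{xf(x)}+Cxm^{\alpha+\eps/4}.
\end{equation}

Since $m^{\eps/4}\sqrt{xf(x)}\le f(x)+xm^{\eps/2}$, the right-hand side of \eqref{eq:err} is at most $\tilde f(x)$ for large $m$. So the flow is nonnegative. The right-hand side is also at most $Cm^{1+\alpha+\eps/4}$. This shows that $\ell_{m+1}\ge f(m+1)$, and that
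\[
 k_x\le\ell_x+r_x+1\le2f(x)+m^{1+\alpha+\eps}\qquad(x\in[m]).
\]
We also have $r_0\ge f(0)$ and $\ell_1\le f(1)+m^{\alpha+\eps}$. Lemma~\ref{lem:least} now gives the bounds on $L_{[m]}(a,b)$ and on the numbers of cars received. The process uses only instructions with positive indices, whose law is invariant under reflection, so the bound on $R_{[m]}(a,b)$ follows by symmetry.
\end{proof}

Let $\beta(x)=\lfloor\rho_*x\rfloor-\lfloor\rho_*(x-1)\rfloor$. Then $|\beta(J)-\rho_*|J||<1$ for every interval $J$. For this configuration we obtain two-sided bounds.

\begin{cor}\label{cor:linear}
Let $\eta=\beta$ and $0<\eps\le1/4$, and let $I$ have $m$ sites. Then w.o.p., for all integers $0\le a,b\le m^{1+2\alpha}$,
\[
 \Big|L_I(a,b)-a-\frac{b-a}{m+1}\Big|\le3m^{\alpha+\eps}\qquad\text{and}\qquad\Big|R_I(a,b)-b+\frac{b-a}{m+1}\Big|\le3m^{\alpha+\eps}.
\]
\end{cor}

\begin{proof}
Lemma~\ref{lem:barrier} with $f$ linear, and a union bound over $(a,b)$, give the two upper bounds with error $m^{\alpha+\eps}$. The traffic is a flow starting at $(a,L_I(a,b))$, and $L_I(a,b)\le a+b+m$. By \eqref{eq:uniform}, w.o.p.\ at most $\rho_*m+m^\alpha$ cars park, for all $a$ and $b$. Hence $L_I(a,b)+R_I(a,b)\ge a+b-m^\alpha-1$, and each lower bound follows from the other upper bound.
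\end{proof}

\subsection{Proof of the concentration bound}

\begin{proof}[Proof of Proposition \ref{prop:improve}]
Fix $0<\eps<1/20$, and let $\gamma=\frac34\alpha+\frac18+2\eps<1$. It suffices to prove that $|Z_n-\rho_*n|\le Cn^\gamma$ w.o.p. We first show that
\begin{equation}\label{eq:aboutmean}
 |Z_n-\bE[Z_n]|\le n^\gamma\quad\text{w.o.p.}
\end{equation}

By Lemma~\ref{lem:shift} we may take $\eta=\beta$ and $Z_n=Z_{[n]}((H,H))$, where $H=\lceil200n^{1+\alpha}\rceil$. Call a flow \emph{central} if all of its values $\ell_x,r_x$ lie in $[H/2,2H]$. Let $\cG$ be the event that every optimal flow on $[n]$ starting at $(H,H)$ is central. Lemma~\ref{lem:steady}, followed by Lemma~\ref{lem:track} with $f\equiv H$ and $W=3n^\alpha$, shows that $\cG$ holds w.o.p.

Let $m=\lfloor n^{3/4}\rfloor$, and divide $[n]$ into consecutive blocks $I_1,\dots,I_N$ with $m\le|I_i|\le2m$. Let $\cF_i$ be generated by the stacks in the first $i$ blocks, and put $M_i=\bE[Z_n\mid\cF_i]$. Let $W=\lceil3(2m)^{\alpha+\eps}\rceil$. We claim that
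\begin{equation}\label{eq:increment}
 |M_i-M_{i-1}|\le4W+2\quad\text{w.o.p., uniformly in $i$.}
\end{equation}

Fix $i$, and write $I=I_i=\{y+1,\dots,z\}$. For a deterministic set $\cX\subseteq\bZ^2$, define
\[
 \Phi(\cX)=\bE\Big[\sup_{p\in\cX}\big(v(p)+\beta([z])+Z_{[n]\setminus[z]}(p)\big)^+\Big],
\]
where $\Phi(\emptyset)=0$ and an empty interval has capacity $0$. This function is increasing in $\cX$. By Lemma~\ref{lem:shift},
\begin{equation}\label{eq:Phi}
 \Phi(\cX+d)\le\Phi(\cX)+v(d)\qquad\text{whenever }v(d)\ge0.
\end{equation}
From now on, let $\cX$ be the set of end states of the flows on $[z]$ that start at $(H,H)$, and let $\cX^\circ\subseteq\cX$ be the set of end states of the central ones. Both sets are $\cF_i$-measurable. By \eqref{eq:gain}, such a flow ending at $p$ has gain $v(p)+\beta([z])$. As $Z_n\ge0$, it follows that $M_i=\Phi(\cX)$. On $\cG$ every optimal flow passes through $\cX^\circ$, so by \eqref{eq:markov} we have w.o.p.
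\begin{equation}\label{eq:central}
 M_i\le\Phi(\cX^\circ)+n\,\bP[\cG^c\mid\cF_i]\le\Phi(\cX^\circ)+1.
\end{equation}

Replace the stacks in $I$ by independent copies, and use primes for the resulting quantities. Put $D=2W(|I|+1)$. For large $n$ we have $D\le H/2$. We also have $2H\le|I|^{1+2\alpha}$, since $\alpha>1/2$ implies that $1+\alpha<\frac34(1+2\alpha)$. Lowering $b$ by $D$ lowers the two linear approximations in Corollary~\ref{cor:linear} by $2W$ and $D-2W$ respectively. Applying that corollary to both copies of the block, we find that w.o.p., for all integers $a,b\in[H/2,2H]$,
\begin{equation}\label{eq:swap}
 L'_I(a,b-D)\le L_I(a,b)\qquad\text{and}\qquad R'_I(a,b-D)\le R_I(a,b)-D+4W.
\end{equation}

Assume that \eqref{eq:swap} holds, and take a central flow on $[z]$ starting at $(H,H)$. Put $a=r_y$ and $b=\ell_{z+1}$. Its restriction to $I$ is nonnegative, so Lemma~\ref{lem:least} gives $L_I(a,b)\le\ell_{y+1}$ and $R_I(a,b)\le r_z$. Now take the traffic of the process on the resampled block with inputs $(a,b-D)$. By \eqref{eq:swap}, we can increase its left output to $\ell_{y+1}$ and its right output to $r_z-D+4W$. The result is a flow on the resampled block which starts at $(r_y,\ell_{y+1})$, so we can append it to the part of the original flow on $[y]$. Thus $(r_z-D+4W,\ell_{z+1}-D)\in\cX'$. We have shown that
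\[
 \cX^\circ\subseteq\cX'+(D-4W,D).
\]
The vector $(D-4W,D)$ has current $4W$. So \eqref{eq:Phi} and \eqref{eq:central} give $M_i\le M_i'+4W+1$ w.o.p., and by symmetry $|M_i-M'_i|\le4W+1$ w.o.p. Since $M_{i-1}=\bE[M_i'\mid\cF_i]$ and $0\le M_i,M_i'\le n$, another application of \eqref{eq:markov} proves \eqref{eq:increment}.

By Lemma~\ref{lem:azuma}, w.o.p.
\[
 |Z_n-\bE[Z_n]|\le n^\eps(4W+2)\sqrt{n/m}\le Cn^{\eps+\frac34(\alpha+\eps)+\frac18},
\]
which proves \eqref{eq:aboutmean}.

It remains to compare $\bE[Z_n]$ with $\rho_*n$. Take the empty configuration and start at the state $(0,0)$. By Corollary~\ref{cor:crude}, w.o.p.
\[
 Z_{[2n]}((0,0))\le Z_{[n]}((0,0))+\max_{\|p\|\le(2n)^6}Z_{[2n]\setminus[n]}(p).
\]
By \eqref{eq:aboutmean} and a union bound, w.o.p.\ the maximum is at most $\bE[Z_n]+n^\gamma$. Hence $\bE[Z_{2n}]\le2\bE[Z_n]+Cn^\gamma$. Iterating this and using \eqref{eq:fekete}, we obtain
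\[
 0\le\rho_*-\frac{\bE[Z_n]}{n}\le C\sum_{j\ge0}(2^jn)^{\gamma-1}\le Cn^{\gamma-1}.
\]
Together with \eqref{eq:aboutmean}, this completes the proof.
\end{proof}

This proves Theorem~\ref{thm:capacity}. From now on we may use \eqref{eq:uniform} and Lemma~\ref{lem:barrier} with any $\alpha\in(1/2,1]$.

\section{The stationary state and the cycle}
\label{sec:stat}

In both proofs of this section we may assume that $\eps$ is small. We take $\alpha=1/2+\eps/4$, and use Lemma~\ref{lem:barrier} with $\eps/4$ in place of $\eps$. The first proof also identifies $\rho_*$.

\begin{proof}[Proof of Theorem \ref{thm:stat}]
The configuration $\eta\equiv1$ is $(1,\alpha)$-even. Apply Lemma~\ref{lem:barrier} on $[n]$ with $f(x)=(1-\rho_*)x(n+1-x)/2$. We find that w.o.p.\ at most $(1-\rho_*)n/2+n^{1/2+\eps/2}$ cars leave through each end, and no site receives more than $n^2$ cars. On the other hand, $S_n$ is the gain of a flow starting at a state $(0,\ell)$ with $0\le\ell\le n$, so it is bounded above by \eqref{eq:uniform}. Therefore
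\begin{equation}\label{eq:Sn}
 |S_n-\rho_*n|\le n^{1/2+\eps}\quad\text{w.o.p.}
\end{equation}
Comparing this with the second part of Theorem~\ref{thm:known} shows that $\rho_*=\rho_c$.

Now let $I\subseteq[n]$ have $m$ sites. If no site receives more than $n^2$ cars, then $\sigma_n(I)$ is the number of cars that park in the process on $I$ with some inputs $0\le a,b\le n^2$. For fixed $a$ and $b$, this number has the law of $S_m$. Indeed, by the abelian property we may let the initial cars of $I$ settle first and then add the other cars one by one, and each addition preserves the law of $\sigma_m$ by \cite{LL}. The theorem follows from \eqref{eq:Sn} at scale $m$ and a union bound over at most $n(n^2+1)^2$ triples $(I,a,b)$.
\end{proof}

When the initial configuration is random, we condition on it before applying the results of Section~\ref{sec:conc}. If $\eta$ is Bernoulli or Poisson with mean $\rho\le1$, then Bernstein's inequality and a union bound show that, for each $\alpha>1/2$, w.o.p.
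\begin{equation}\label{eq:even}
 \big|\eta(J)-\rho|J|\big|\le m^\alpha/2\qquad\text{for all intervals }J\subseteq[m],
\end{equation}
uniformly in $\rho$. The same holds if $\rho m$ cars are placed independently and uniformly on $[m]$.

\begin{proof}[Proof of Theorem \ref{thm:cycle}]
Cut the cycle at an edge, so that its sites form the interval $[n]$. Suppose first that $\delta:=\rho_c-k/n\ge n^{-1/2+\eps}$. Let $H=\lceil\delta(n+1)^2/8\rceil$ and $f(x)=H-\delta x(n+1-x)/2$. By \eqref{eq:even} and Lemma~\ref{lem:barrier}, w.o.p.\ both outputs of the process on $[n]$ with inputs $(H,H)$ are at most
\[
 H-\delta n/2+n^{1/2+\eps/2}\le H,
\]
and no site receives more than $n^2$ cars. Increasing both outputs to $H$ turns the traffic into a nonnegative flow around the cycle. By Lemma~\ref{lem:least}, the process on the cycle makes at most $n^3$ visits in total.

Now suppose that $k\ge\rho_cn+n^{1/2+\eps}$. If the process stops after fewer than $\exp(n^c)$ visits, then its traffic gives a flow on $[n]$ with gain $k$, starting at a state $p$ with $\|p\|\le\exp(n^c)$. By Lemma~\ref{lem:shift} and Theorem~\ref{thm:capacity}, there is a $c'>0$ such that $\bP[Z_{[n]}(p)\ge k]\le C\exp(-n^{c'})$ for every $p$. We take $c=c'/2$ and apply a union bound over $p$.
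\end{proof}

\section{Upper bounds on the number of visits}
\label{sec:upper}

In this section and the next, we fix $0<\eps<1/20$ and take $\alpha=1/2+\eps$. The critical case follows directly from the barrier lemma.

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:crit}]
By \eqref{eq:even} and Lemma~\ref{lem:barrier} with $f\equiv0$, w.o.p.\ at most $2n^{1/2+2\eps}$ cars leave $[n]$, and every site receives at most $n^{3/2+2\eps}$ cars. The total number of jumps is at most the sum, over all cars, of the number of steps that their random walks need to leave $[n]$. This sum has second moment $O(n^6)$. By the Cauchy--Schwarz inequality, the exceptional event therefore contributes $o(1)$ to both expectations. As $\eps$ is arbitrary, the upper bounds follow.
\end{proof}

Below the critical density we can use convex barriers. These turn a bound on the number of visits at one scale into a smaller bound at the next scale down.

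\begin{proof}[Proof of the upper bound in Theorem \ref{thm:sub}]
Let $\delta=\rho_c-\rho>0$. Let $\cE_m$ be the event that, for every $z$ with $|z|\le m$, the site $z$ receives at most $m^{3/2+3\eps}$ cars in the process on $\{z-m+1,\dots,z+m-1\}$ with both inputs equal to $\lfloor\delta m^2/2\rfloor$. By \eqref{eq:even} and Lemma~\ref{lem:barrier} with $f(x)=\delta(x-z)^2/2$, the event $\cE_m$ holds w.o.p., uniformly in $\delta$.

Fix $n$, and let $N_m=\max_{|z|\le m}V_{[-n,n]}(z)$, where sites outside $[-n,n]$ count as unvisited. Suppose that $\cE_m$ holds and that $N_{2m}\le\delta m^2/2$. Then at most $\lfloor\delta m^2/2\rfloor$ cars enter each of the above intervals from each side, so Lemma~\ref{lem:least} gives $N_m\le m^{3/2+3\eps}$. If moreover
\begin{equation}\label{eq:m0}
 m^{1/2-3\eps}\ge8/\delta,
\end{equation}
then $N_m\le\delta(m/2)^2/2$, which is the hypothesis that we need at scale $m/2$.

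Now let $m$ satisfy \eqref{eq:m0}, and suppose that $\cE_{2^jm}$ holds for every $j\ge0$. The numbers $N_{2^jm}$ are almost surely bounded in $j$, so the hypothesis $N_{2^{j+1}m}\le\delta(2^jm)^2/2$ holds for all large $j$. By downward induction on $j$, we get $V_{[-n,n]}(0)\le m^{3/2+3\eps}$. This holds for every $n$, and hence
\[
 \bP\big[V>m^{3/2+3\eps}\big]\le\sum_{j\ge0}\bP[\cE_{2^jm}^c]\le C\exp(-m^c)
\]
for all $m$ satisfying \eqref{eq:m0}. It follows that $\bE[V^k]\le C\delta^{-k(3+6\eps)/(1-6\eps)}$. Since $\eps$ is arbitrary, this is the required bound.
\end{proof}

\section{Lower bounds on the number of visits}
\label{sec:lower}

Throughout this section we assume that $n$ is large and that
\[
 \rho_c-n^{-1/2}\le\rho\le\rho_c.
\]
We put $t=\lceil\sqrt n\rceil$, and write $L=L_{[n]}(0,0)$ and $R=R_{[n]}(0,0)$.

The error in Theorem~\ref{thm:capacity} is slightly larger than a typical surplus of cars, so that theorem alone does not force any car to leave. We overcome this by also using the exact inequality $\bE[Z_n]\le\rho_cn$.

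\begin{lem}\label{lem:exit}
We have $\bP[L>t]\ge cn^{-\eps}$.
\end{lem}

\begin{proof}
Let $X=Z_n-\rho_cn$ and $q=\bP[X\le t]$. We have $\bE[X]\le0$ by \eqref{eq:fekete}. Also $X\ge-n$ always, and $X\ge-n^{1/2+\eps}$ w.o.p. Thus
\[
 0\ge(1-q)t-qn^{1/2+\eps}-o(1),
\]
which gives $q\ge n^{-\eps}/3$.

Since $0<\rho_c<1$, the variance of $\eta(0)$ is bounded away from zero. By the Berry--Esseen theorem, $\eta([n])\ge\rho_cn+4t$ with probability at least $c$. Conditionally on $\eta$, the capacity $Z_{[n]}((0,t))$ has the law of $Z_n$. So, with probability at least $cn^{-\eps}$,
\[
 \eta([n])\ge\rho_cn+4t\qquad\text{and}\qquad Z_{[n]}((0,t))\le\rho_cn+t.
\]
Suppose that both inequalities hold and that $L\le t$. Increasing the left output of the traffic to $t$ gives a flow that starts at $(0,t)$ and has gain $\eta([n])-t-R$. Hence $R\ge2t$. We conclude that $\bP[\max\{L,R\}>t]\ge cn^{-\eps}$, and the lemma follows because $L$ and $R$ have the same law.
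\end{proof}

Next we show that so many cars cannot leave unless the sites at a slightly smaller scale are visited very often.

\begin{lem}\label{lem:height}
For every integer $m$ with $\frac12n^{1-6\eps}\le m\le n^{1-6\eps}$, we have $\bE[V_{[n]}(m+1)]\ge cn^{3/2-7\eps}$.
\end{lem}

\begin{proof}
Since $(\rho_c-\rho)m\le\sqrt m$, it follows from \eqref{eq:even} that w.o.p.\ $\eta$ is $(\rho_c,\alpha)$-even on $[m]$. Apply Lemma~\ref{lem:barrier} with $f(x)=xt/2$, and let $b=\lfloor(m+1)t/2\rfloor$. We find that w.o.p.
\[
 L_{[m]}(0,b)\le t/2+m^{1/2+2\eps}\le t.
\]
If $V_{[n]}(m+1)\le b$, then at most $b$ cars enter $[m]$ from the right, and so $L\le L_{[m]}(0,b)$ by Lemma~\ref{lem:least}. Lemma~\ref{lem:exit} therefore gives
\[
 \bP\big[V_{[n]}(m+1)>b\big]\ge cn^{-\eps}-C\exp(-m^c).
\]
As $b\ge cn^{3/2-6\eps}$, the result follows.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm:sub} and \ref{thm:crit}]
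First let $\rho=\rho_c$. By Lemma~\ref{lem:exit}, the expected number of cars that leave $[n]$ is at least $cn^{1/2-\eps}$. Summing the bound of Lemma~\ref{lem:height} over $m$, we get
\[
 \frac1n\sum_{x\in[n]}\bE\big[V_{[n]}(x)\big]\ge cn^{3/2-13\eps}.
\]
Since $\eps$ is arbitrary, this completes the proof of Theorem~\ref{thm:crit}.

Now let $\rho=\rho_c-\delta$ with $\delta>0$ small, and take $n=\lfloor\delta^{-2}\rfloor$. The number of visits increases with the interval, and the model is translation invariant. So, for $m$ as in Lemma~\ref{lem:height},
\[
 \bE[V]\ge\bE\big[V_{[n]}(m+1)\big]\ge c\delta^{-3+14\eps}.
\]
Jensen's inequality gives $\bE[V^k]\ge\bE[V]^k$, and Theorem~\ref{thm:sub} follows.
\end{proof}

\section{Further questions}
\label{sec:questions}

The exponents in Theorems~\ref{thm:sub} and~\ref{thm:crit} are exact, but we do not expect the exponent $1/2$ in Theorems~\ref{thm:stat} and~\ref{thm:capacity} to be. Levine and Silvestri \cite{LS} conjecture that the stationary state is \emph{hyperuniform}, which would mean fluctuations of order $n^\chi$ for some $\chi<1/2$. Simulations of the closely related Oslo model \cite{GDM} suggest that $\chi=1/4$. We have not proved hyperuniformity: our iteration has its fixed point at exactly $1/2$. We expect that any exponent below $1/2$ in Theorem~\ref{thm:capacity} would remove the $o(1)$ terms from Theorems~\ref{thm:sub} and~\ref{thm:crit}, and would lead to the same Brownian scaling limit as for parking.

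Our lower bounds come from the randomness of the initial configuration. For a regularly spaced initial configuration the upper bounds still hold, but the true exponents should be smaller and should be governed by $\chi$. We have also counted visits without asking when they occur, and the rate at which activity decays in time at $\rho_c$ remains to be found.

Finally, for parking in dimensions two and three, the exponent $3$ is replaced by $1$ and $1/3$ respectively \cite{BP}. We conjecture that these are also the exponents for ARW with Bernoulli or Poisson initial conditions, for every sleep rate. The resampling argument of Section~\ref{sec:conc} uses the fact that a single edge separates the revealed sites from the others, so a proof would seem to need a different way of exposing the stacks.

\end{document}
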